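\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{mythm}{Theorem}
\newtheorem{thmlet}{Theorem}
\renewcommand{\thethmlet}{\Alph{thmlet}}
\newtheorem{prp}{Proposition}[section]
\newtheorem{lmm}[prp]{Lemma}
\def\P{\mathbb P}\def\Z{\mathbb Z}\def\E{\mathbb E}\def\F{\mathbb F}
\def\bP{\mathbf P}\def\cC{\mathcal C}\def\cE{\mathcal E}\def\cK{\mathcal K}
\def\om{\omega}\def\Om{\Omega}\def\al{\alpha}\def\ep{\epsilon}
\def\la{\lambda}\def\La{\Lambda}\def\vp{\varphi}
\def\tnd{\textnormal{d}}\def\spn{\textnormal{sp}}\def\II{\textnormal{II}}
\def\Aut{\textnormal{Aut}}\def\SU{\textnormal{SU}}\def\ev{\textnormal{ev}}

\begin{document}

\title{Equidistribution in All Genera for the Curves Counted by\\
the Gromov-Witten Invariants of the Projective Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
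\noindent
We show that almost all plane curves of large degree~$d$ and genus~$g$ through $3d-1+g$ random points are equidistributed, with a power-saving error term independent of~$g$. The proof reduces this to an energy bound for one equivariant Gromov-Witten invariant, which we obtain from a positive formula in terms of floor diagrams. If $g=O(d)$, the tangent lines and the nodes of the curves are equidistributed as well.
\end{abstract}

\tableofcontents

\section{Introduction}

The Gromov-Witten (or GW-) invariant $N_{g,d}$ of $\P^2$ is the number of irreducible curves of degree~$d$ and geometric genus~$g$ through $3d-1+g$ general points. The size of such invariants is controlled by the energy of the curves being counted. Zinger~\cite{Zi} proved an exponential bound in the energy, after a factorial normalization, for projective spaces in each fixed genus. Bounds for other targets appear in \cite{Ir,Mc}. For $\P^2$ and fixed~$g$, Guo, Tian, and Xu~\cite{GTX} established the precise asymptotics predicted in~\cite{DI}. These results say how many curves there are. We determine where their energy is located, for all genera at once.

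Throughout the paper,
$$d\in\Z^+,\qquad 0\le g\le\binom{d-1}2,\qquad N=3d-1+g.$$
We denote by $\om$ the Fubini-Study form for which a line has area~1. A curve of degree~$d$ then has energy~$d$, and $\om^2$ is a probability measure. Choose $N$ independent points with law~$\om^2$, and then choose uniformly one of the $N_{g,d}$ curves through them. We call the result~$C$ the \textsf{random curve} and write $\E$ for the expectation. The notation $A\lesssim B$ means that $A\le cB$ for an absolute constant~$c$.

\begin{mythm}\label{equi_thm}
For all $d$ and $g$ and every smooth real 2-form $\al$ on $\P^2$,
$$\E\bigg|\frac1d\int_C\al-\int_{\P^2}\om\wedge\al\bigg|^2\lesssim \|\al\|_{C^2}^2\,d^{-1/16}.$$
\end{mythm}

Thus $[C]/d$ converges to $\om$ in probability as $d\to\infty$, however $g$ varies with~$d$. For example, fix a ball in~$\P^2$. For most configurations of points, almost every curve through them has about the same share of its energy in this ball as the ball's share of the volume of~$\P^2$.

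Let $\F=\P(T\P^2)$ be the variety of pointed lines and $\la$ be its $\SU(3)$-invariant probability measure. The map $x\mapsto(x,T_xC)$ pushes $\om|_C/d$ forward to a probability measure $\la_C$ on~$\F$.

\begin{mythm}\label{nodes_thm}
For all $d$ and $g$ and every smooth real function $\vp$ on $\F$,
\begin{equation}\label{tang_e}
\E\bigg|\int_{\F}\vp\,\tnd\la_C-\int_{\F}\vp\,\tnd\la\bigg|^2\lesssim\|\vp\|_{C^3}^2\,N d^{-17/16}.
\end{equation}
If $d\to\infty$ and $g=O(d)$, then $2d^{-2}$ times the counting measure on the nodes of~$C$ converges weakly in probability to~$\om^2$.
\end{mythm}

Symmetry gives the expectation of $[C]$, but not concentration around it. For instance, a random $d$-fold line has the same expectation. For smooth curves, which are parametrized by an open subset of a projective space, Theorem~\ref{equi_thm} is close to the results of Shiffman and Zelditch~\cite{SZ} and Dinh and Sibony~\cite{DS}. In lower genus, the curves form a singular subvariety of degree~$N_{g,d}$, and their equations have no independent coefficients.

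The first step in the proof shows that it suffices to treat a single form~$\al$, the one for which $\int_C\al$ is the moment map of a circle action on the space of curves. This step is a version of the classical Bogoliubov inequality used by Mermin~\cite{Me}. The law of the moment map is a Duistermaat-Heckman measure, and its moments are equivariant GW-invariants. Theorem~\ref{floor_thm} computes them. It is an equivariant extension of the floor diagram count of Brugall\'e and Mikhalkin~\cite{BM}, and we prove it with the degeneration used by Cooper and Pandharipande~\cite{CP}. Theorem~\ref{var_thm} bounds the second moment. Its proof uses local modifications of diagrams, in the spirit of Kesten's pattern argument~\cite{Ke}, and needs no precise asymptotics for~$N_{g,d}$. We have not optimized the exponents. The method uses the invariance of~$\om^2$ and does not cover other distributions of the points.

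Theorems~\ref{floor_thm} and~\ref{var_thm} are stated in Section~\ref{state_subs}. The rest of Section~\ref{main_sec} deduces Theorems~\ref{equi_thm} and~\ref{nodes_thm} from them. Theorem~\ref{floor_thm} is proved in Section~\ref{equiv_sec}. Section~\ref{var_sec} reduces Theorem~\ref{var_thm} to a structural property of random floor diagrams, which is established in Section~\ref{comb_sec}.

\section{Main theorems and their applications}\label{main_sec}

\subsection{The moment map and floor diagrams}\label{state_subs}

Let $V^\circ\subset|\mathcal O_{\P^2}(d)|$ be the locus of irreducible nodal curves of geometric genus~$g$, and let $V$ be its closure. We use the following standard facts; see \cite{Ha,HM}. The variety $V$ is irreducible of dimension~$N$ and degree~$N_{g,d}$, and it contains all reduced irreducible curves of degree~$d$ and geometric genus~$g$. The open subset $V^\circ$ is smooth. The normalizations of its members form a smooth proper family $\pi\colon\cC\to V^\circ$, with a map $f\colon\cC\to\P^2$ that immerses each fiber. Define
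$$\Om=\pi_*f^*\om^2,\qquad m=\frac{|z_1|^2-|z_2|^2}{|z_1|^2+|z_2|^2+|z_3|^2},\qquad \mu(C)=2\int_Cm\,\om .$$
The form $\Om$ is the Weil-Petersson form of the family; see~\cite{AS}. The evaluation map from the $N$-fold fiber product $\cC^N$ to $(\P^2)^N$ is generically finite of degree~$N_{g,d}$. Pulling back the product measure and integrating along the fibers of $\cC^N\to V^\circ$, we find that the law of the random curve is $\Om^N/N_{g,d}$.

A \textsf{floor diagram} of genus $g$ and degree $d$ consists of
\begin{enumerate}[label=$\bullet$,leftmargin=*]
\item a connected graph without loops, with $d$ vertices (\textsf{floors}) and $d-1+g$ \textsf{edges};
\item $d$ \textsf{ends}, each attached to a floor (ends are not counted as edges);
\item distinct \textsf{heights} $h_x\in(0,1)$ of the floors and \textsf{weights} $w_e\in\Z^+$ of the edges.
\end{enumerate}
An end has weight 1 and runs from height~0 to its floor. At each floor, the total weight arriving from below must exceed the total weight leaving upward by~1. We call this the \textsf{balancing condition}.

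The \textsf{length} $\ell_e$ of an edge or end is the difference of its two heights, and its \textsf{area} is $a_e=w_e\ell_e$. Two edges are \textsf{parallel} if they join the same floors. The automorphisms of a diagram permute the ends at each floor and the parallel edges of equal weight. We equip the set of isomorphism classes of diagrams with the measure
\begin{equation}\label{nu_e}
\nu_{g,d}=\frac1{|\Aut|}\prod_{\text{edges and ends}}\!\!\!\!w_e^2\ell_e\prod_{\text{floors}}\tnd h_x .
\end{equation}

\begin{thmlet}\label{floor_thm}
For all $d$ and $g$ and every $\ep\in\mathbb C$,
$$\int_{V^\circ}e^{\ep\mu}\,\frac{\Om^N}{N!}=\int\prod_{\textnormal{edges and ends}}\!\!\frac{\sinh(\ep a_e)}{\ep a_e}\;\tnd\nu_{g,d}.$$
\end{thmlet}

In particular, the total mass of $\nu_{g,d}$ is $Z_{g,d}=N_{g,d}/N!$. The function $\mu$ has the same law as $\sum a_eU_e$, where the diagram has law $\bP=\nu_{g,d}/Z_{g,d}$ and the $U_e$ are independent and uniform on $[-1,1]$. Therefore,
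\begin{equation}\label{second_e}
\E\,\mu^2=\frac13\int\sum_{\text{edges and ends}}\!\!\!\!a_e^2\;\tnd\bP .
\end{equation}
For conics and for smooth cubics, this gives $5/21$ and $3/11$. The same values follow from the weights of the circle action on $V=\P^5$ and $V=\P^9$.

\begin{thmlet}\label{var_thm}
For all $d$ and $g$, $\E\,\mu^2\lesssim d^{15/8}$.
\end{thmlet}

The trivial bound is $4d^2$. Since $\mu$ has the form $\int_C\al$, a bound of order $o(d^2)$ is necessary for equidistribution. We show next that it is also sufficient.

\subsection{K\"ahler geometry of the Severi variety}

Each $v\in T_CV^\circ$ has a unique lift $\tilde v$ along the fiber of~$\pi$ such that $n_v=\tnd f(\tilde v)$ is orthogonal to~$C$. The normal field $n_v$ is nonzero if $v\ne0$, and
$$|v|^2\equiv\Om(v,Jv)=2\int_C|n_v|^2\om .$$
Thus $\Om$ is a K\"ahler form. All gradients and Poisson brackets below are taken with respect to it. For a function $\vp$ on~$\F$ and a 2-form $\al$ on~$\P^2$, set
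$$F_\vp(C)=\int_C\vp(x,T_xC)\,\om,\qquad F_\al(C)=\int_C\al .$$
The second function is the special case $\vp(x,T)=\al|_T/\om|_T$ of the first. In this case $\int\vp\,\tnd\la=\int\om\wedge\al$, because the average of all lines is the current~$\om$.

\begin{lmm}\label{grad_lmm}
At every point of $V^\circ$,
$$|\nabla F_\al|^2\lesssim\|\al\|_{C^1}^2\,d,\qquad |\nabla F_\vp|^2\lesssim\|\vp\|_{C^2}^2\,N .$$
\end{lmm}

\begin{proof}
By Cartan's formula, $\tnd F_\al(v)=\int_C\iota_{\tilde v}f^*\tnd\al$. The first bound follows from the Cauchy-Schwarz inequality.

The form $\iota_{\tilde v}f^*\om$ vanishes on the fiber, so $\tilde v$ preserves the area form to first order. The point moves with velocity~$n_v$, and its tangent line turns with velocity~$\nabla^\perp n_v$. Hence
$$\tnd F_\vp(v)=\int_C\big(\langle A,n_v\rangle+\langle B,\nabla^\perp n_v\rangle\big)\om,$$
where $A$ and $B$ are pulled back from sections over~$\F$ determined by~$\tnd\vp$. The derivative of the map $C\to\F$ is $\lesssim1+|\II|$, where $\II$ is the second fundamental form of~$C$. Integration by parts on the normalization thus gives
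$$|\tnd F_\vp(v)|\lesssim\|\vp\|_{C^2}\int_C(1+|\II|)|n_v|\,\om .$$
By the Gauss equation and the Gauss-Bonnet Theorem, $\int_C|\II|^2\om\lesssim d+g$. This gives the second bound.
\end{proof}

\begin{lmm}\label{poisson_lmm}
If $F_0,F_1,F_2$ are bounded smooth functions on $V^\circ$ with bounded gradients, then
$\E\big(\{F_0,F_1\}F_2\big)=\E\big(F_0\{F_1,F_2\}\big)$.
\end{lmm}

\begin{proof}
By the Leibniz rule, we need to show that $\E\{F_0F_2,F_1\}=0$. For every compactly supported smooth function~$\chi$,
$$\E\big(\chi\{F_0F_2,F_1\}\big)=-\E\big(F_0F_2\{\chi,F_1\}\big).$$
It thus suffices to find such functions $\chi_k$ with values in $[0,1]$ so that $\chi_k\to1$ almost everywhere and $\E|\nabla\chi_k|^2\to0$.

Choose a homogeneous polynomial $\sigma$ on $|\mathcal O_{\P^2}(d)|$ that vanishes on $V-V^\circ$, but not on~$V$. Scale it so that $u=\log\|\sigma\|^2\le0$ in a Fubini-Study norm, and let $\theta\ge0$ be the curvature form of this norm. Set $\chi_k=\chi(u/k)$, with $\chi=1$ on $[-1,0]$ and $\chi=0$ on $(-\infty,-2]$. By Fubini's Theorem on~$\cC^{N-1}$, the form $\Om^{N-1}$ is an average of currents of integration over linear sections $\Gamma\subset V$ of dimension~1 and degree at most~$N_{g,d}$. On each component of $\Gamma$ where $\sigma\not\equiv0$, the function $u_k=\max(u,-2k)$ satisfies $\tnd\tnd^cu_k+\theta\ge0$. Therefore,
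$$\int\tnd u_k\wedge\tnd^cu_k=\int(-u_k)(\tnd\tnd^cu_k+\theta)+\int u_k\theta\le2k\int\theta .$$
It follows that $\int\tnd\chi_k\wedge\tnd^c\chi_k\wedge\Om^{N-1}=O(1/k)$ for fixed $d$ and~$g$.
\end{proof}

\subsection{Proofs of Theorems~\ref{equi_thm} and~\ref{nodes_thm}}

For $\xi\in\mathfrak{su}(3)$, let $m_\xi$ be the function on $\P^2$ with mean zero and $\tnd m_\xi=\iota_\xi\om$. Then $\mu_\xi=2\int_Cm_\xi\om$ satisfies $\tnd\mu_\xi=\iota_\xi\Om$. The quadratic form $\xi\mapsto\E\mu_\xi^2$ is conjugation-invariant and hence a multiple of the Killing form. Since $m$ is one of the functions~$m_\xi$, Theorem~\ref{var_thm} gives $\E|\mu_\xi|\lesssim d^{15/16}$ for every $\xi$ in a fixed basis of~$\mathfrak{su}(3)$.

Let $F=F_\vp$. Since $\{\mu_\xi,F\}=\pm\xi F$, Lemma~\ref{poisson_lmm} gives
\begin{equation}\label{bog_e}
\E(\xi F)^2=\big|\E\big(\mu_\xi\{F,\xi F\}\big)\big|\lesssim d^{15/16}\sup|\nabla F|\,\sup|\nabla(\xi F)| .
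\end{equation}
The group $\SU(3)$ is transitive on $\F$, so the mean of $\gamma\mapsto F(\gamma C)$ on $\SU(3)$ is $d\int\vp\,\tnd\la$ for every~$C$. We apply the Poincar\'e inequality on $\SU(3)$ to this function and take the expectation. By the invariance of the law of~$C$,
$$\E\Big|F-d\int\vp\,\tnd\la\Big|^2\lesssim\sum_\xi\E(\xi F)^2,$$
with the sum taken over the basis. Since $\xi F_\vp=F_{\xi\vp}$ and $\xi F_\al=F_{\mathcal L_\xi\al}$, Theorem~\ref{equi_thm} and~\eqref{tang_e} follow from~\eqref{bog_e} and Lemma~\ref{grad_lmm}.

The remaining claim of Theorem~\ref{nodes_thm} follows from~\eqref{tang_e} and the next lemma. Its proof adapts the geometric intersection argument of Dujardin~\cite{Du}.

\begin{lmm}
Let $C_j$ be irreducible nodal curves of degrees $d_j\to\infty$ and genera $O(d_j)$. If $\la_{C_j}\to\la$, then $2d_j^{-2}$ times the counting measure on the nodes of $C_j$ converges to~$\om^2$.
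\end{lmm}

\begin{proof}
Call a point of the normalization \textsf{$r$-regular} if $|\II|\le1/r$ on the intrinsic $r$-ball around it. Given $\delta>0$, we first find $r$ such that the other points have area at most $\delta d_j$ for large~$j$.

Choose affine coordinates $(z,w)$ so that the center of the projection $z$ lies on no~$C_j$. Since $\la_{C_j}\to\la$, we can discard area $\delta d_j/2$ and consider only the points with $|z|,|w|,|\tnd w/\tnd z|\le B$, for a fixed~$B$. Tile the $z$-plane by squares of side~$s$, and consider the components of the preimages of the concentric open squares of side~$2s$. Their total area is $O(d_j)$. A component of degree $k\ge2$ contains at least $k/2$ of the $O(d_j)$ critical points of~$z$, counted with multiplicity. Thus the components that are not graphs of area at most~$1/2$ have total degree~$O(d_j)$. The points under consideration on them have area $O_B(s^2d_j)$, which is at most $\delta d_j/2$ for small~$s$. The holomorphic maps from a square to $\P^2$ of area at most $1/2$ form a normal family. The remaining points over the original squares are therefore $r$-regular for some $r=r(s,B)$.

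Let $\psi\ge0$ be continuous on $\P^2$. Let $\chi$ be a continuous $[0,1]$-valued function of two lines that vanishes near the diagonal. Rescale a fixed bump function to get $\kappa_t\ge0$, supported in $[0,t]$, so that $\kappa_t(\textnormal{dist}(\cdot,q))$ has integral~1 on each line through~$q$. Define a continuous kernel on $\F\times\F$ by
$$k_t\big((x,L),(x',L')\big)=\psi(q)\,\chi(L,L')\,\kappa_t(\textnormal{dist}(x,q))\,\kappa_t(\textnormal{dist}(x',q)),\qquad q=L\cap L' .$$
Its integral against $\la\times\la$ is the mean $I$ of $\psi(L\cap L')\chi(L,L')$ over pairs of lines. Its integral against $\la$ in one variable is at most $\sup\psi$. For fixed~$t$, the corresponding integrals against $\la_{C_j}$ converge uniformly. Hence the pairs of $r$-regular points contribute at least $I-2\delta\sup\psi-o(1)$ to the integral of $k_t$ against $\la_{C_j}\times\la_{C_j}$.

Suppose $t$ is small in terms of $r$ and~$\chi$, and $k_t\neq0$ at such a pair. The branches through $x$ and $x'$ then meet transversally at a node~$p$ within $O(t^2)$ of~$q$. The points $x$ and $x'$ lie within intrinsic distance $O(t)$ of the two preimages of~$p$. Each node thus accounts for at most $2d_j^{-2}(\psi(p)+o_t(1))$, uniformly in~$j$. We now let $j\to\infty$, $t\to0$, $\delta\to0$, and $\chi\to1$, in this order, and obtain
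$$\liminf_{j\to\infty}\,2d_j^{-2}\sum_{\text{nodes }p}\psi(p)\ge\int\psi\,\om^2 .$$
Since $C_j$ has at most $d_j^2/2$ nodes, the claim follows.
\end{proof}

\section{The equivariant computation}\label{equiv_sec}

\subsection{Moments as GW-invariants}

Let $\mathbb C^*$ act on $\P^2$ with weights $(1,-1,0)$, and let $\ep$ be the equivariant parameter. Denote by $L$ the line $z_3=0$ and by $H$ its equivariant class. This class is represented by the equivariant form $\om+\ep m$. Its restriction $\mathsf h=H|_L$ satisfies
\begin{equation}\label{hL_e}
\mathsf h^2=\ep^2,\qquad\int_L1=0,\qquad\int_L\mathsf h=1,\qquad[\Delta_L]=\mathsf h\otimes1+1\otimes\mathsf h .
\end{equation}
Let $\mathfrak M_n$ be the moduli space of $n$-marked genus~$g$ degree~$d$ stable maps to $\P^2$ relative to~$L$, with $d$ ordered simple contacts. Define
$$I_n=\frac1{d!}\int_{[\mathfrak M_n]^{\textnormal{vir}}}\prod_{i=1}^n\ev_i^*H^2\in\mathbb Q[\ep].$$

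\begin{lmm}\label{moments_lmm}
For all $n$, $I_n=\int_{V^\circ}(\Om+\ep\mu)^n$.
\end{lmm}

\begin{proof}
The image cycle and the marked points define an equivariant morphism from $\mathfrak M_n$ to $|\mathcal O_{\P^2}(d)|\times(\P^2)^n$. The degrees $d_i$ and geometric genera $g_i$ of the reduced components of an image cycle satisfy $\sum d_i\le d$ and $\sum g_i\le g$. Such cycles move in families of dimension at most $\sum(3d_i-1+g_i)$. This number is less than~$N$ unless the cycle is reduced and irreducible of genus~$g$. The image of $\mathfrak M_n$ therefore has dimension $N+n$, which is the virtual dimension. Its only component of this dimension is the closure $Y$ of the image of~$\cC^n$.

Over a general point of $Y$ lie $d!$ maps, given by the normalization with an ordering of the contacts. They are unobstructed, since the normal bundle is $K_C\otimes\mathcal O(3)$. The equivariant virtual class thus pushes forward to $d!\,[Y]$, and
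$$I_n=\int_{\cC^n}\prod_{i=1}^n\ev_i^*(\om+\ep m)^2 .$$
Integration along the fibers of $\cC^n\to V^\circ$ gives the claim.
\end{proof}

\subsection{Proof of Theorem~\ref{floor_thm}}

By Lemma~\ref{moments_lmm}, the left-hand side in Theorem~\ref{floor_thm} is $\sum_nI_n/n!$. We compute $I_n$ by the degeneration formula of Li~\cite{Li}, applied equivariantly. This formula expresses $I_n$ as a sum over connected graphs of relative maps to the components of the special fiber. Each graph is divided by the order of its automorphism group. Each node of contact order~$w$ contributes a factor~$w$ and an insertion of~$[\Delta_L]$.

Degenerate $(\P^2,L)$ to the normal cone of~$L$. The special fiber is the union of $\P^2$ and a ruled surface~$X_1$ over~$L$, and $L$ specializes to the outer section $L_1\subset X_1$. Extend the first insertion as $H$ times the class of the proper transform of $L\times\mathbb A^1$. It then specializes to $[L_1]\mathsf h$ on~$X_1$. Extend the other insertions by pullback. These restrict to the scalar $\ep^2$ on~$X_1$. By the fundamental class axiom, the graphs with any of the other marked points on $X_1$ contribute zero. After $n$ such steps, we obtain a chain $X_1,\ldots,X_n,\P^2$. The surface $X_i$ carries exactly one marked point, with insertion $[L_i]\mathsf h$, and $\P^2$ carries none.

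Consider a connected piece of genus $g'$ with $r$ contact points and $s\in\{0,1\}$ marked points. Let $k$ be its degree over~$L$ if it lies in some~$X_i$, and its degree if it lies in~$\P^2$. In both cases, its virtual dimension is
$$2k+g'-1+r+s.$$
By~\eqref{hL_e}, each contact point carries $1$ or~$\mathsf h$. An equivariant integral over a proper space vanishes if the degree of the integrand is less than the dimension. There are thus two cases.
\begin{enumerate}[label=$\bullet$,leftmargin=*]
\item Suppose $k\ge1$. The integrand has degree at most $r+2s$. So $k=s=1$, $g'=0$, and every contact point carries~$\mathsf h$. The integral is then non-equivariant. It counts the sections of $X_i$ with prescribed zeros and poles through a given point, and so equals~1; see \cite{CP,Co}. The total contact order with the outer section exceeds that with the inner section by~1. These pieces are the floors, and there are $d$ of them.
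\item Suppose $k=0$. Then $r\ge2$, and all classes $\mathsf h$ are pulled back by the same map from the moduli space to~$L$. Up to a power of~$\ep$, the integrand has degree at most $1+s$. So $g'=0$ and $r=2$, and the piece is a cover of a fiber of some degree~$w$, fully ramified at both sections. It pairs its contact insertions $\beta,\beta'$ to $w^{-1}\int_L\beta\beta'$ if $s=0$. By the divisor axiom, it pairs them to $\int_L\mathsf h\beta\beta'$ if $s=1$.
\end{enumerate}

Pieces of the second type join into chains, which are the edges and the ends. A chain receives the insertion~1 at each of its two extremities, because a floor takes the factor $\mathsf h$ from~$[\Delta_L]$. Together with its nodes, a chain of weight~$w$ with $j$ marked points contributes
$$w^{j+1}\int_L\mathsf h^j=\begin{cases}w^{j+1}\ep^{j-1},&\text{if $j$ is odd};\\0,&\text{if $j$ is even}.\end{cases}$$
This includes the chains with no pieces, which contribute zero.

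We now write $1/n!$ as the volume of $\{0<t_1<\ldots<t_n<1\}$ and place the $i$-th marked point at height~$t_i$. Forgetting the marked points on the chains leaves a floor diagram. Since every chain carries a marked point, the automorphisms of the diagram act freely on the markings. This produces the factor $1/|\Aut|$ in~\eqref{nu_e}, and the factor $1/d!$ in $I_n$ removes the ordering of the ends. The sum over the markings of an edge or end of weight~$w$ and length~$\ell$ is
$$\sum_{j\text{ odd}}w^{j+1}\ep^{j-1}\frac{\ell^j}{j!}=w^2\ell\;\frac{\sinh(\ep w\ell)}{\ep w\ell}.$$
This establishes Theorem~\ref{floor_thm}.\qed

\section{Proof of Theorem~\ref{var_thm}}\label{var_sec}

\subsection{Removable floors}

Since $|\mu|\le2d$, we may assume from now on that $d$ is larger than any given absolute constant. The \textsf{span} $\spn(x,y)$ of two floors is the difference of their ranks in the order of the heights. The span of an edge is that of its two floors. By the balancing condition, the edges crossing any given height have total weight at most~$d$. Thus
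\begin{equation}\label{flux_e}
w_e\le d,\qquad\sum_{\text{edges}}a_e\le d,\qquad\sum_{\text{edges}}w_e\,\spn(e)\le d^2 .
\end{equation}
By~\eqref{second_e}, we need to show that edges of large area are rare. There are many ways to insert a new floor or a new cycle into such an edge. The difficulty is to remove one elsewhere at a small cost.

Let
$$\La=\log\log\log d,\qquad M=e^{\La^2},\qquad K=M^2,\qquad R=e^K .$$
Then $R$ eventually exceeds every power of $\log d$, while $R^K=d^{o(1)}$. The \textsf{valence} of a floor is the number of edges and ends at it. We call a floor $x$ \textsf{removable} if
\begin{enumerate}[label=(R\arabic*),leftmargin=*]
\item it carries an end, its valence is at most $K$, and each edge at $x$ has area at most~$K$;
\item every neighbor $y$ of $x$ has valence at most $R$ and height $h_y\ge1/R$;
\item if two distinct edges join $x$ to $y$ and $y'$, then $|h_y-h_{y'}|\ge R^{-3}|h_x-h_{y'}|$.
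\end{enumerate}

\begin{prp}\label{struct_prp}
With $\bP$-probability $1-O(1/d)$, uniformly in $g$, a floor diagram has either a removable floor or at least $d^{3/4}$ pairs of parallel edges.
\end{prp}

This proposition is proved in Section~\ref{comb_sec}.

\subsection{Three modifications of diagrams}

Set $A=d^{7/8}$, and call a diagram \textsf{bad} if it has an edge of area at least~$A$. Denote by $B_{g',d'}$ the $\nu_{g',d'}$-measure of the bad diagrams, with the same value of~$A$. Each modification below matches diagrams equipped with certain choices of edges, ends, or floors. It preserves the automorphism groups of these decorated objects. The measures are therefore related by the ratio of the products in~\eqref{nu_e}.

\medskip\noindent\emph{Splitting an edge.}
Replace an edge of weight~$w$ and length~$\ell$ by an ordered pair of parallel edges of weights $w_1+w_2=w$. This raises the genus by~1 and multiplies the density by $(w_1w_2/w)^2\ell$.

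If $w\ell\ge A$, then $w\ge A$. The splittings with $w_1,w_2\ge w/3$ then have total factor $\gtrsim w^3\ell\ge A^3$. They produce two edges of area at least~$A/3$, and a diagram has at most $3d/A$ such edges. Hence $A^3B_{g-1,d}\lesssim(d/A)^2Z_{g,d}$.

On the other hand, the total factor over all splittings of a diagram is at most $\sum w_e^3\ell_e\le d^3$ by~\eqref{flux_e}. Merging two parallel edges of a bad diagram leaves it bad. Therefore,
\begin{equation}\label{par_e}
\nu_{g,d}\big(\text{bad, with at least $d^{3/4}$ parallel pairs}\big)\le d^{9/4}B_{g-1,d}\lesssim d^{-1/8}Z_{g,d}.
\end{equation}

\medskip\noindent\emph{Inserting a floor.}
Subdivide an edge of weight~$w$ running from height $h$ to $h+\ell$ by a new floor at height~$t$, and attach one new end to this floor. This raises the degree by~1 and multiplies the density by $t\,w^2(t-h)(h+\ell-t)\ell^{-1}\tnd t$. If $w\ell\ge A$, the integral of this factor over the middle third of the edge is $\gtrsim w^2\ell^3\ge A^3/d$. The new floor is then the top of an edge of area at least~$A/3$, so there are at most $3d/A$ ways to reverse the operation. Hence
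\begin{equation}\label{ins_e}
B_{g,d-1}\lesssim d^2A^{-4}Z_{g,d}=d^{-3/2}Z_{g,d}.
\end{equation}

\medskip\noindent\emph{Contracting a removable floor.}
Let $x$ be removable, and let $e_0$ be a shortest edge at~$x$, joining it to~$y$. Delete $x$, $e_0$, and one end at~$x$. Attach the set $S$ of the other edges and ends at $x$ to~$y$. By (R3) and the choice of~$e_0$, no edge becomes a loop or reverses its direction. The result is a floor diagram of genus~$g$ and degree~$d-1$. It is bad if the original diagram is, since $K<A$.

The original diagram is determined by the new one together with $y$, $S$, and~$h_x$. The weight $w_0$ of $e_0$ is determined by $S$ through the balancing condition. By (R1) and (R2), there are at most $d\,(3R)^K$ choices of $(y,S)$. By (R2) and (R3), the old length of each element of $S$ is at most $R^3$ times its new length. The deleted end has length at most~1, and
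$$\int_{w_0|h_x-h_y|\le K}w_0^2|h_x-h_y|\,\tnd h_x\le K^2 .$$
Along with~\eqref{ins_e}, this gives
\begin{equation}\label{rem_e}
\nu_{g,d}\big(\text{bad, with a removable floor}\big)\le d\,K^2(3R^4)^KB_{g,d-1}\le d^{-1/2+o(1)}Z_{g,d}.
\end{equation}

By \eqref{par_e}, \eqref{rem_e}, and Proposition~\ref{struct_prp}, $\bP(\text{bad})\lesssim d^{-1/8}$. By~\eqref{flux_e}, the sum of $a_e^2$ over the edges is always at most~$d^2$, and is at most $Ad$ if the diagram is not bad. The ends contribute at most~$d$. Theorem~\ref{var_thm} now follows from~\eqref{second_e}.\qed

\section{Key combinatorial estimates}\label{comb_sec}

At most $d^{3/2}$ pairs of floors have span at most~$\sqrt d$. By~\eqref{flux_e}, at most $d^{3/2}$ edges have larger span. Proposition~\ref{struct_prp} thus holds for every diagram if $g>3d^{3/2}$. We assume below that $g\le3d^{3/2}$ and set $\eta=N/d^2$. The plan is to dominate $\bP$ by a simpler measure, up to a nearly exponential factor.

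\subsection{A lower bound}

\begin{lmm}\label{low_lmm}
$Z_{g,d}\ge e^{-O(N)}\eta^{-3g}/g!$.
\end{lmm}

\begin{proof}
Number the floors by height and set $W_k=\min(k,d-k)$. Attach $1+W_k-W_{k-1}\in\{0,1,2\}$ ends to the $k$-th floor. Join it to the next floor by $n_k$ edges of total weight~$W_k$. The balancing condition then holds. We take $n_k=1$ for $k\notin[d/3,2d/3]$ and distribute the $g$ additional edges evenly over the other values of~$k$. For these values, $n_k\le4N/d\le W_k/2$. Since $w^2\ge\binom{w+1}2$,
$$\frac1{n!}\sum_{w_1+\ldots+w_n=W}\prod w_i^2\ge\frac1{n!}\binom{W+2n-1}{3n-1}\ge e^{-O(n)}\frac{W^{3n-1}}{n^{4n}}$$
whenever $n=1$ or $n\le W/2$.

We restrict the lowest height to $[1/4,1/2]$ and each gap between consecutive floors to $[1/(4d),1/(2d)]$. Since $\prod W_k\ge e^{-O(d)}d^{d-1}$, this gives
$$Z_{g,d}\ge e^{-O(N)}\prod_{k=1}^{d-1}\frac{W_k^{3n_k-1}}{d^{n_k+1}n_k^{4n_k}}\ge e^{-O(N)}d^{2g}\Big(\frac dN\Big)^{4(d+g)}\ge e^{-O(N)}\frac{\eta^{-3g}}{N^g}.$$
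The claim follows because $N^g\le e^Ng!$.
\end{proof}

\subsection{A majorizing measure}

Label the floors of a diagram by $1,\ldots,d$, and choose a spanning tree $T$ of maximal total weight. We call the other $g$ edges \textsf{chords}. The diagram is determined by the following \textsf{data}: the unweighted tree~$T$, the numbers $b=(b_x)$ of ends at the floors, the heights, and an ordered list of the chords with their weights. We call an edge \textsf{light} if its weight is at most $W=\eta^{-1}(\log d)^{-5}$. The \textsf{scale} of an edge is $k_e=\lfloor\log_2w_e\rfloor$.

Let $\cK(T,b,S)$ consist of the zero vector and the vectors $(k_e)_{e\in T}$ of all diagrams with the given $T$ and $b$ for which $S$ is the set of endpoints of the light chords.

\begin{lmm}\label{scale_lmm}
$|\cK(T,b,S)|\le e^{O(N+\La d)}(\log d)^{2|S|}$.
\end{lmm}

\begin{proof}
An edge that is not light has at most $\log_2(d/W)+2\lesssim(N/d)\log\log d$ possible scales. There are thus $e^{O(N+\La d)}$ choices for the set of such edges of $T$ and their scales.

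Root $T$ at the floor~1, and let $T_e$ be the set of floors that $e$ separates from the root. If $e\in T$ is light, so is every chord joining $T_e$ to its complement, by the maximality of~$T$. Summing the balancing condition over $T_e$ gives $w_e=|\beta_e-c|$. Here $\beta_e$ depends only on $T$ and~$b$, and $c$ is the sum of the net inflows through light chords at the floors in~$S\cap T_e$. Any two of the sets $S\cap T_e$ are nested or disjoint, so there are at most $2|S|$ distinct nonempty ones. For the empty set, $c=0$.

Suppose $n$ light edges share the same nonempty set, and hence the same~$c$. Their scales are determined by the position of $c$ relative to the numbers $\beta_e\pm2^i$ with $0\le i\le\log_2d$. This leaves $\lesssim n\log d$ possibilities. The product of the numbers $n$ over all the sets is at most~$e^d$.
\end{proof}

For given heights in $(0,1)$, define a measure $q$ on the possible chords by
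$$q\big(\{x,y\},w\big)=c_0\eta^3w^2|h_x-h_y|\,e^{-\eta w\,\spn(x,y)}\cdot\begin{cases}(\log d)^4,&\text{if }w\le W;\\1,&\text{if }w>W.\end{cases}$$
The sum of $|h_x-h_y|$ over the pairs of span $r$ is at most~$r$. Furthermore,
$$r\sum_{w\ge1}w^2e^{-\eta wr}\lesssim\eta^{-3}r^{-2},\qquad\sum_{w\le W}w^2\sum_{r\ge1}re^{-\eta wr}\le W\eta^{-2}=\eta^{-3}(\log d)^{-5}.$$
For a small absolute constant $c_0>0$, the measure $q$ thus has mass at most~1 and
\begin{equation}\label{tail_e}
q(\spn>r)\le\min\Big(\frac1r+\frac1{\log d},\ \frac{(\log d)^4}r\Big)\qquad\forall\,r\ge1 .
\end{equation}

We now define a measure $\bP'$ of mass at most 1 on the set of all data, with no balancing condition imposed.
\begin{enumerate}[label=$\bullet$,leftmargin=*]
\item Choose a uniform labeled tree $T$ and a uniform subset $S$ of the floors. Attach $d$ ends to independent uniform floors. Then choose $k\in\cK(T,b,S)$ uniformly.
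\item Choose $h_1\in(0,1)$ uniformly. Choose the height increments along the edges of $T$ independently, with densities $p_{k_e}(u)=\frac12\,4^{k_e}|u|\exp(-2^{k_e}|u|)$. Discard the outcome unless all heights lie in $(0,1)$.
\item Choose the list of chords according to $q^{\otimes g}$.
\end{enumerate}

\begin{lmm}\label{major_lmm}
Let $\cE$ be a set of data that is invariant under relabeling the floors and reordering the chords. The $\bP$-probability that a diagram has data in $\cE$, for some maximal tree, is at most $e^{O(N+\La d)}\bP'(\cE)$.
\end{lmm}

\begin{proof}
The $\nu_{g,d}$-measure in question is at most
$$\frac1{d!\,g!}\sum\int\prod_x\frac1{b_x!}\prod_{\text{edges}}w_e^2\ell_e\;\tnd h,$$
with the sum and the integral taken over the data in $\cE$ that come from diagrams. By~\eqref{flux_e}, we can insert the factor $e^{-a_e}$ for each $e\in T$ and $e^{-\eta w_e\spn(e)}$ for each chord, at the total cost~$e^{d+N}$. For $e\in T$, we have $w_e^2\ell_ee^{-a_e}\le8p_{k_e}(\ell_e)$.

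By Lemma~\ref{scale_lmm}, $\prod p_{k_e}(\ell_e)$ is at most $e^{O(N+\La d)}(\log d)^{2|S|}$ times the average of such products over $k\in\cK(T,b,S)$. Averaging over $S$ as well costs a further factor~$2^d$. Since $|S|$ is at most twice the number of light chords, the powers of $\log d$ are absorbed by the definition of~$q$. The normalizations of the laws of $T$ and $b$ give $(d^{d-2}/d!)(d^d/d!)\le e^{2d}$. The expression above is thus at most
$$e^{O(N+\La d)}\frac{(c_0\eta^3)^{-g}}{g!}\,\bP'(\cE).$$
The claim now follows from Lemma~\ref{low_lmm}.
\end{proof}

\subsection{Proof of Proposition~\ref{struct_prp}}

We consider only diagrams with fewer than $d^{3/4}$ pairs of parallel edges.

Suppose first that $g\ge\La d$. At most $\La d/4+d^{3/4}\le g/2$ chords then have span at most~$\La/4$. By~\eqref{tail_e}, this event has $\bP'$-measure at most $2^g(5/\La)^{g/2}$. Since $N+\La d\lesssim g$, its $\bP$-probability is at most $e^{-g}$ by Lemma~\ref{major_lmm}.

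Suppose from now on that $g<\La d$, so that $N\le2\La d$. Set $n=d/(100M)$. We first exclude four events.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item Fewer than $d/M$ floors carry an end. A union bound over the set of these floors shows that $\bP'\le2^dM^{-d}$.
\item More than $n$ chords have span greater than $\sqrt R$. By~\eqref{tail_e}, $\bP'\le2^gR^{-n/4}$.
\item More than $n$ floors are joined by edges of $T$ to some set $U$ of at most $dR^{-3/4}$ floors. The Pr\"ufer code of $T$ then has at least $n/2$ entries in~$U$. Hence $\bP'\le4^dR^{-3n/8}$.
\item More than $n$ floors $x$ of degree at most $K$ in $T$ have two neighbors $y,y'$ in $T$ with $|h_y-h_{y'}|<|h_x-h_{y'}|/R$. The logarithms of the lengths of the two edges then differ by at most~$2/R$. The density of $\log|u|$ under each $p_k$ is at most~1. If we reveal the increments floor by floor, starting at the root, each floor thus has this property with conditional probability at most $2K^2/R$. Hence $\bP'\le2^dR^{-n/2}$.
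\end{enumerate}
Since $\log M=\La^2$ and $n\log R=Md/100$, each of these bounds is at most $e^{-\La^2d/2}$. By Lemma~\ref{major_lmm}, each of the four events has $\bP$-probability at most~$e^{-d}$.

We next control the heights. Choose an independent uniform point in the height range of each edge and end. Together with the heights of the floors, this gives $N$ numbers. By~\eqref{nu_e}, their density on each combinatorial type is constant. The resulting set is therefore distributed as a set of $N$ independent uniform points in~$(0,1)$.

Among $N$ such points, consider the number lying below $1/R$ and the number lying within $1/(RN)$ of an earlier point. Each is dominated by a binomial variable with parameters $N$ and~$2/R$. With probability at least $1-2e^{-2N/(3R)}=1-O(1/d)$, both are at most $4N/R$. The points with no earlier point nearby are far from one another, so every other point is near at most two of them. Thus at most $12N/R$ points lie within $1/(RN)$ of another.

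Let $U$ be the set of floors that have valence greater than~$R$, or height less than~$1/R$, or height within $1/(RN)$ of that of another floor. The valences add up to at most~$2N$. We may therefore assume that
$$|U|\le18N/R\le dR^{-3/4}.$$

We now discard the following floors.
\begin{enumerate}[label=$\bullet$,leftmargin=*]
\item The endpoints of the chords of span greater than $\sqrt R$, the neighbors of $U$ in~$T$, and the floors described in~(d). There are at most $4n$ of these.
\item The floors within span $\sqrt R$ of $U$. There are at most $3\sqrt R\,|U|\le n$ of these.
\item The floors of valence greater than $K$, the endpoints of the edges of area greater than~$K$, and the endpoints of parallel edges. There are at most $2N/K+2d/K+2d^{3/4}\le n$ of these.
\item The floors $x$ for which some floor $y$ has $\spn(x,y)\le\sqrt R$ and $|h_x-h_y|>R/d$. The largest such height difference, summed over~$x$, is at most $2\sqrt R$. There are thus at most $2d/\sqrt R\le n$ of these.
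\end{enumerate}
Since (a) is excluded, at least $100n$ floors carry an end. One of them, say~$x$, is not discarded. It satisfies (R1). None of its neighbors lies in~$U$, so it satisfies (R2).

To verify (R3), take two edges joining $x$ to $y$ and~$y'$. They are not parallel, so $y\ne y'$. If both lie in~$T$, then (R3) holds because $x$ is not as in~(d). Otherwise, one of them is a chord and has length at most~$R/d$. Since $y\notin U$, we have $|h_y-h_{y'}|\ge1/(RN)$. Therefore,
$$|h_x-h_{y'}|\le\frac Rd+|h_y-h_{y'}|\le\Big(\frac{R^2N}d+1\Big)|h_y-h_{y'}|\le R^3|h_y-h_{y'}| .$$
Thus $x$ is removable.\qed

\end{document}
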